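# $q$-Gaussian factors with finitely many generators need not be free group factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M_q(d)$ be the von Neumann algebra generated by the field operators of $d<\infty$ quons. We prove that $M_q(d)$ is not a free group factor once $q^2d$ exceeds a constant, which is uniform for $|q|$ bounded away from $1$. This answers the finite-dimensional isomorphism problem for $q$-Gaussian algebras in the negative. For fixed $q\ne0$, the factors $M_q(d)$ fall into infinitely many isomorphism classes. For fixed large $d$, they fall into continuum many. We also prove non-isomorphism with free group factors for multiparameter quons.

## 1. Introduction

The multiparameter quon relations are
$$l_i^*l_j=\delta_{ij}+q_{ij}\,l_jl_i^*\qquad(1\le i,j\le d).$$
Meljanac, Perica and Svrtan [MPS] expressed the number operators $\mathcal N_k$ of the Fock representation in terms of the $l_i$ and $l_i^*$. A basic question about these models is whether the parameters change the algebra of observables or only its presentation.

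Let $Q=(q_{ij})$ be real symmetric with entries in $(-1,1)$. The field operators $X_i=l_i+l_i^*$ generate a von Neumann algebra $M_Q$, on which the vacuum state $\tau$ is a faithful trace [BS]. When all $q_{ij}=q$, we get the $q$-Gaussian algebra $M_q(d)$ [BKS]. For $q=0$ this is the free group factor $L(\mathbb F_d)$.

**Previous results.** Guionnet and Shlyakhtenko [GS] proved that $M_q(d)\cong L(\mathbb F_d)$ when $|q|$ is small enough in terms of $d$. Nelson and Zeng [NZ] extended this to small $Q$. For $d=\infty$, Caspers [Ca], building on [BCKW], proved that $M_q(\infty)\not\cong L(\mathbb F_\infty)$ for $q\neq0$. Ding and Yang [DY] proved that $M_q(\infty)$ determines $q$.

For $2\le d<\infty$ and every $q$, the algebra $M_q(d)$ closely resembles a free group factor. It is a non-injective factor [Ri, No], it is strongly solid [Av], and its generators have Lipschitz conjugate variables [MS]. Moreover, $C^*(l_1,\dots,l_d)$ does not depend on $q$ [Ku]. Whether $M_q(d)$ is always a free group factor is recorded as open in [AJW, DY].

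**New results.** Fix $q_0\in(0,1)$. The constants $C,c>0$ in the following statements depend only on $q_0$, and $d$ is always finite.

**Theorem A.** *If $|q|\le q_0$ and $q^2d\ge C$, then $M_q(d)\not\cong L(\mathbb F_n)$ for all $2\le n\le\infty$.*

**Theorem B.** *Let $0<|q|\le q_0$, let $m\in\{1,2,4,8,\dots\}$, and let $d\ge(C/q^2)^m$. Then $M_q(d)\not\cong M_p(n)$ whenever $2\le n<\infty$ and $np^{2m}<1$. In particular, for fixed $q\ne0$, each isomorphism class contains $M_q(d)$ for only finitely many $d$.*

By contrast, the factors $M_0(d)$, $d\ge2$, were recently shown by OpenAI to be all isomorphic; see [Sh]. We do not use that result.

**Theorem C.** *Let $J\subset(-1,1)$ be a nondegenerate interval. For all sufficiently large $d$, the factors $M_q(d)$, $q\in J$, fall into continuum many isomorphism classes.*

**Theorem D.** *Suppose that $|q_{ij}|\le q_0$, $0<|q|\le q_0$, and*
$$\varepsilon_Q:=d^{-1/2}+d^{-1}\big\|(q_{ij}-q)_{i,j}\big\|_{\rm op}\le c|q|^{5/2}.$$
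*Then $M_Q\not\cong L(\mathbb F_n)$ for all $2\le n\le\infty$.*

For example, let the $q_{ij}$, $i\le j$, be i.i.d. in $[-q_0,q_0]$ with mean $q\neq0$. The fourth power of the matrix $(q_{ij}-q)$ has expected trace $O(d^3)$, so Theorem D applies with probability tending to $1$.

We do not decide the range between the theorem of [GS] and $q^2d\ge C$. In particular, the case $d=2$ remains open.

**Method.** For large $d$, the fields approximately solve the cubic equation $d^{-1}\sum_iX_iX_aX_i=qX_a$. When $q\ne0$, this equation is rigid. In a suitable larger algebra, every nearby copy of $X$ can be conjugated almost back into the original algebra. A free group factor, however, can be rotated continuously onto a free copy of itself, and the two facts are incompatible.

Sections 2–4 prove Theorem D, which already gives Theorem A under the stronger condition $d\ge C|q|^{-5}$. Section 5 corrects $X$ to an exact solution and proves Theorems A and B. Section 6 proves Theorem C.

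## 2. Regular tuples and the quon fields

Let $(N,\tau)$ be a tracial von Neumann algebra. Unmarked norms are operator norms. For a tuple $A=(A_1,\dots,A_d)$ we use the normalized norm
$$\|A\|_2^2=d^{-1}\sum_a\|A_a\|_2^2$$
and its inner product. Linear maps, and multiplication by elements of $N$, act entrywise. The notation $A=B+O(\theta)$ means $\|A-B\|_2\le C\theta$.

For self-adjoint tuples $X,Y$ and $\lambda\in\mathbb R$, put
$$\Phi_{Y,X}(\zeta)=\frac1d\sum_iY_i\zeta X_i,\qquad \Phi_X=\Phi_{X,X},\qquad S_X=\frac1d\sum_iX_i^2,$$
$$F_\lambda(X)=\Phi_X(X)-\frac\lambda2(S_XX+XS_X),\qquad \omega(X)=\Big\|\frac1d\sum_iX_i\otimes X_i^{\rm op}\Big\|_{\min}.$$
The operator $\Phi_{Y,X}$ is self-adjoint on $L^2(N)$. Given $q$, let $K_X$ be the $d\times d$ matrix over $N$ with entry
$$(K_X)_{ia}=X_aX_i-qX_iX_a$$
in row $i$ and column $a$. We will use the identity
$$\|[X,\zeta]\|_2^2=\tau(\zeta^*S_X\zeta)+\tau(\zeta S_X\zeta^*)-2\langle\Phi_X\zeta,\zeta\rangle.\tag{1}$$

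**Definition.** Let $0<|q|<1$, $\kappa\ge1$ and $M\subset N$. A self-adjoint tuple $X\in M^d$ is *$(q,\kappa,\varepsilon)$-regular for $M\subset N$* if the following hold.

- **(R1)** $\|X_a\|\le\kappa$ for all $a$, and $\|\zeta-\tau(\zeta)\|_2\le\kappa\|[X,\zeta]\|_2$ for all $\zeta\in N$.
- **(R2)** $|q|\,\|S_X-1\|\le\varepsilon$ and $\|K_X\|\le\varepsilon d$.
- **(R3)** There is a $*$-preserving linear map $\Gamma:N\to M$ such that, for all $\zeta\in N$,
$$\|\Gamma\zeta\|\le\kappa\|\zeta\|_1,\qquad\|\Phi_X\zeta-\Gamma\zeta\|_2\le\varepsilon\|\zeta\|_2.$$

When $N=M$ we say *regular in $M$*.

### Fock space facts

Assume $|q_{ij}|\le q_0$. In the rest of this section, constants depend only on $q_0$.

Identify $L^2(M_Q)$ with Fock space. Polynomials in the fields correspond to finite linear combinations of words, and words with different multisets of letters are orthogonal. Let $H_n$ be the subspace of degree $n$, let $P_n$ be its projection, and put $\mathcal N=\sum_k\mathcal N_k$. Right multiplication by $X_i$ is $r_i+r_i^*$, where $r_i$ is the right creation operator. We use the following standard facts:
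$$\Big\|\sum_il_il_i^*\Big\|\le(1-q_0)^{-1},\tag{2}$$
$$[l_i,r_j]=0,\qquad[l_i^*,r_j]=\delta_{ij}\prod_kq_{ik}^{\mathcal N_k},\tag{3}$$
$$\|x\|\le C(n+1)\|x\|_2\qquad(x\in H_n).\tag{4}$$
Inequality (2) is from [BS]. The identities (3) follow from the twisted-derivative formula for $l_i^*$ [MPS, (21)]. Inequality (4) is due to Bożejko [Bo]; see [No] for the multiparameter case. By duality it gives $\|P_n\zeta\|_2\le C(n+1)\|\zeta\|_1$.

**Lemma 1.** *Let $X$ be the tuple of fields, let $0<|q|\le q_0$, and put*
$$\Gamma=\frac1d\sum_i\prod_kq_{ik}^{\mathcal N_k}.$$
*Then $\|S_X-1\|$, $\omega(X)$ and $\|\Phi_X-\Gamma\|_{L^2\to L^2}$ are at most $Cd^{-1/2}$. If $d\ge C$, then $X$ is $(q,C,C\varepsilon_Q)$-regular in $M_Q$, and $\|F_q(X)\|_2\le C\varepsilon_Q$.*

For constant $Q$ we have $\Gamma=q^{\mathcal N}$, and the estimate on $\Phi_X-\Gamma$ is known; see [DY, §2].

*Proof.* By (2), $\|\sum_il_ib_i\|\le C\sqrt d\max_i\|b_i\|$ for any operators $b_i$. This gives the first three estimates, because
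$$\sum_iX_i^2-d=\sum_il_i^2+\Big(\sum_il_i^2\Big)^*+\sum_i(1+q_{ii})l_il_i^*,$$
$$\sum_iX_i\otimes X_i^{\rm op}=2\operatorname{Re}\sum_il_i\otimes X_i^{\rm op},\qquad d(\Phi_X-\Gamma)=2\operatorname{Re}\sum_il_i(r_i+r_i^*).$$

The map $\Gamma$ acts on each word by a real scalar depending only on its multiset of letters. Hence it preserves adjoints and has norm at most $q_0^n$ on $H_n$. By (4) and its dual form,
$$\|\Gamma\zeta\|\le C\sum_n(n+1)^2q_0^n\|\zeta\|_1.$$
This proves (R3). If $\tau(\zeta)=0$, then (1) gives $\|[X,\zeta]\|_2^2\ge2(1-q_0-Cd^{-1/2})\|\zeta\|_2^2$, which proves (R1).

To estimate $K_X$, let $\|b_i\|\le C$. The matrix $[b_il_a]_{i,a}$ is a column times a row, so its norm is at most $C\sqrt d$. The same bound holds for $[l_ab_i]_{i,a}$, since (2) gives
$$\sum_i\Big\|\sum_al_ab_iv_a\Big\|_2^2\le C\sum_{i,a}\|b_iv_a\|_2^2\le Cd\sum_a\|v_a\|_2^2.$$
Taking adjoints, it also holds for $[l_i^*b_a]_{i,a}$ and $[b_al_i^*]_{i,a}$. Now
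$$(K_X)_{ia}=(q_{ia}-q)l_il_a^*+\delta_{ia}+l_aX_i+l_a^*l_i^*-qX_il_a-ql_i^*l_a^*.$$
The first term gives the matrix $\operatorname{diag}(l_i)\,(q_{ia}-q)_{i,a}\operatorname{diag}(l_a)^*$. Therefore $\|K_X\|\le C\varepsilon_Qd$, which completes (R2).

Finally, for any tuple $Z$ and any matrix $K$ over a tracial algebra,
$$\Big\|\Big(\frac1d\sum_iZ_iK_{ia}\Big)_a\Big\|_2\le\frac{\|K\|}d\|Z\|_2.\tag{5}$$
The bound on $F_q(X)$ follows, since $F_q(X)_a=d^{-1}\sum_iX_i(K_X)_{ia}+\frac q2[S_X,X_a]$. ∎

## 3. Rigidity of regular tuples

In this section, constants depend only on $\kappa$. The first lemma is standard; compare [AY].

**Lemma 2.** *Let $X,Y$ be self-adjoint tuples in a semifinite von Neumann algebra, and let $\zeta\in L^2$. Then*
$$|\langle\Phi_{Y,X}\zeta,\zeta\rangle|^2\le\langle\Phi_Y|\zeta^*|,|\zeta^*|\rangle\,\langle\Phi_X|\zeta|,|\zeta|\rangle,\tag{6}$$
$$\|[X,|\zeta|]\|_2^2\le2\|Y\zeta-\zeta X\|_2^2.\tag{7}$$

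*Proof.* Write $\zeta=v|\zeta|$. Then
$$\operatorname{Tr}(\zeta^*Y_i\zeta X_i)=\big\langle|\zeta|^{1/2}v^*Y_iv|\zeta|^{1/2},\ |\zeta|^{1/2}X_i|\zeta|^{1/2}\big\rangle.$$
The two vectors have squared norms $\operatorname{Tr}(|\zeta^*|Y_i|\zeta^*|Y_i)$ and $\operatorname{Tr}(|\zeta|X_i|\zeta|X_i)$, so Cauchy–Schwarz gives (6). Expanding the square and using (6) with $2\sqrt{st}\le s+t$, we get
$$\|Y\zeta-\zeta X\|_2^2\ge\tfrac12\|[Y,|\zeta^*|]\|_2^2+\tfrac12\|[X,|\zeta|]\|_2^2.\qquad∎$$

Next we linearize $F_\lambda$. For self-adjoint tuples $X,Y,Z$, put
$$b=\frac1d\sum_iZ_iX_i,\qquad b'=\frac1d\sum_iY_iZ_i,\qquad h=\frac{b-b'}2,$$
and define
$$\begin{aligned}(D_{Y,X}Z)_a={}&\frac1d\sum_i(Y_iY_aZ_i+Y_iZ_aX_i+Z_iX_aX_i)\\&-\frac\lambda2\big((b+b')X_a+Y_a(b+b')+S_YZ_a+Z_aS_X\big).\end{aligned}$$
Telescoping gives $F_\lambda(Y)-F_\lambda(X)=D_{Y,X}(Y-X)$. The derivative of $F_\lambda$ at $X$ is $D_{X,X}$.

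**Lemma 3.** *If $X,Y$ are $(q,\kappa,\varepsilon)$-regular and $|\lambda-q|\le\varepsilon$, then $\|h\|_2\le\kappa\|Z\|_2$ and*
$$D_{Y,X}Z=\Phi_{Y,X}Z-qZ-q(Yh-hX)+O(\varepsilon\|Z\|_2).$$

*Proof.* Clearly $\|b\|_2,\|b'\|_2\le\kappa\|Z\|_2$. We work modulo $O(\varepsilon\|Z\|_2)$. By (5) and (R2), the tuple $(d^{-1}\sum_iZ_iX_aX_i)_a$ equals $qbX$. The same estimate for $Y$, after taking adjoints, shows that $(d^{-1}\sum_iY_iY_aZ_i)_a$ equals $qYb'$.

In the second line of the definition, we may replace $\lambda$ by $q$, and then $S_X,S_Y$ by $1$. Adding the terms gives the formula. ∎

**Proposition 4.** *Let $X$ be $(q,\kappa,\varepsilon)$-regular for $M\subset N$, with map $\Gamma$. Let $Y$ be $(q,\kappa,\varepsilon)$-regular for some $M_1\subset N$. Suppose that $|\lambda-q|\le\varepsilon$ and $\eta:=\|Y-X\|_2\le1/(2\kappa)$. Put*
$$\theta=|q|^{-1}\big((\varepsilon+\eta^{2/3})\eta+\|F_\lambda(X)\|_2+\|F_\lambda(Y)\|_2\big).$$
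*Then there is a unitary $u\in N$ such that*
$$u^*Yu=X+q^{-1}\Gamma(Y-X)+O(\theta).$$
*In particular, $u^*Yu$ is within $O(\theta)$ of $M^d$.*

*Proof.* Put $Z=Y-X$. We may assume $\eta>0$.

*Step 1: the operator $\Psi=\Phi_{Y,X}-\Phi_X$ has norm $O(\varepsilon+\eta^{2/3})$ on $L^2(N)$.*

Let $\zeta\in N$ with $\|\zeta\|_2=1$, and let $s>0$. Write $\zeta=\zeta_0+\zeta_1$ with $\zeta_0=\zeta1_{[0,s]}(|\zeta|)$. Then
$$\|\zeta_0\|\le s,\qquad\|\zeta_1\|_1\le1/s,\qquad\|\zeta_1\|_2\le1.$$
Since $\Psi\zeta_0=d^{-1}\sum_iZ_i\zeta_0X_i$, we have $\|\Psi\zeta_0\|_2\le\kappa s\eta$. By (6) and (R3) for $X$ and $Y$, both $|\langle\Phi_{Y,X}\zeta_1,\zeta_1\rangle|$ and $|\langle\Phi_X\zeta_1,\zeta_1\rangle|$ are at most $\kappa s^{-2}+\varepsilon$. As $\Psi$ is self-adjoint,
$$|\langle\Psi\zeta,\zeta\rangle|\le2\kappa s\eta+2\kappa s^{-2}+2\varepsilon.$$
Now take $s=\eta^{-1/3}$.

*Step 2: an approximate intertwiner.*

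Put $\xi=1+h$ and $W=q^{-1}\Gamma Z$. Lemma 3 gives
$$q(Y\xi-\xi X)=\Phi_{Y,X}Z-F_\lambda(Y)+F_\lambda(X)+O(\varepsilon\eta).$$
By Step 1 and (R3), it follows that $Y\xi-\xi X=W+O(\theta)$.

The tuple $W$ is self-adjoint, and $\|W_a\|\le\kappa|q|^{-1}\|Z_a\|_2$. Since $\eta^2/|q|\le\theta$,
$$\zeta W=O(\theta)\ \text{ and }\ W\zeta=O(\theta)\quad\text{whenever }\|\zeta\|_2\le\kappa\eta.\tag{8}$$
Put $X'=X+W$. Applying (8) to $h$, we obtain
$$Y\xi-\xi X'=O(\theta).\tag{9}$$

*Step 3: replacing $\xi$ by a unitary.*

By (7) and (9), $[X',|\xi|]=O(\theta)$. Since $\tau(|\xi|)\ge\operatorname{Re}\tau(\xi)$, we have $\||\xi|-1\|_2\le\|\xi-1\|_2\le\kappa\eta$. Thus (8) gives $[X,|\xi|]=O(\theta)$. By (R1),
$$|\xi|=\gamma+O(\theta),\qquad\text{where }\gamma=\tau(|\xi|)\ge1-\kappa\eta\ge\tfrac12.$$
As $N$ is finite, $\xi=u|\xi|$ for some unitary $u\in N$. The element $\zeta=\xi-\gamma u$ is $O(\theta)$, and also satisfies $\|\zeta\|_2\le\||\xi|-1\|_2\le\kappa\eta$. By (8) and (9),
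$$\gamma(Yu-uX')=(Y\xi-\xi X')-Y\zeta+\zeta X+\zeta W=O(\theta).\qquad∎$$

A *symmetric deformation* of $M\subset N$ consists of a pointwise $\|\cdot\|_2$-continuous one-parameter group $(\alpha_t)$ of trace-preserving automorphisms of $N$, and a trace-preserving automorphism $\beta$ with
$$\beta|_M=\mathrm{id},\qquad\beta\alpha_t=\alpha_{-t}\beta.$$
The use of $\beta$ below is Popa's transversality argument [Po].

**Proposition 5.** *There is $c=c(\kappa)>0$ with the following property. Suppose that $X$ is $(q,\kappa,\varepsilon)$-regular for $M\subset N$, and that*
$$|\lambda-q|\le\varepsilon\le c|q|,\qquad\|F_\lambda(X)\|_2\le c|q|^{5/2}.\tag{10}$$
*Then, for every symmetric deformation and every $t\in\mathbb R$,*
$$\rho(t):=\inf_{u\in\mathcal U(N)}\|u^*\alpha_t(X)u-X\|_2<\tfrac12.$$

*Proof.* Let $\eta_0=c_1|q|^{3/2}$ with $c_1\le1/(2\kappa)$, and suppose $\rho(t)<\eta_0$. Some unitary conjugate $Y$ of $\alpha_t(X)$ is within $\eta_0$ of $X$. It is regular for the corresponding conjugate of $\alpha_t(M)$, and $\|F_\lambda(Y)\|_2=\|F_\lambda(X)\|_2$.

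By Proposition 4, some tuple $v^*\alpha_t(X)v$, with $v$ unitary, is within $O(\theta)$ of $M^d$. Since $\beta$ fixes $M$,
$$v^*\alpha_t(X)v=\beta(v)^*\alpha_{-t}(X)\beta(v)+O(\theta).$$
Applying $\alpha_t$ gives
$$\rho(2t)\le C\theta\le C\big(c+c_1^{2/3}+2c/c_1\big)\eta_0.$$
Choose first $c_1$ and then $c$ so that the right side is less than $\eta_0$. Then $\rho(t)<\eta_0$ implies $\rho(2t)<\eta_0$. By continuity, $\rho<\eta_0$ near $0$, and hence everywhere. ∎

## 4. An obstruction

**Proposition 6.** *There is $c=c(\kappa)>0$ with the following property. Let $M=M_p(n)$, where either*

- *$n<\infty$, $m$ is a power of two and $np^{2m}<1$; or*
- *$p=0$, $n\le\infty$ and $m=1$.*

*Then no $(q,\kappa,\varepsilon)$-regular tuple $X$ in $M$ satisfies (10) together with $\|X\|_2=1$ and $\omega(X)\le(c|q|)^m$.*

*Proof.* Let $N=M_p(2n)$, built on two copies of the alphabet of $M$. Second quantization [BKS] of the rotations of $\mathbb R^n\oplus\mathbb R^n$ and of the reflection $1\oplus(-1)$ gives a symmetric deformation of $M\subset N$. The automorphism $\alpha=\alpha_{\pi/2}$ sends the first alphabet to the second. Let $E$ be the conditional expectation onto $M$, viewed also as a projection on $L^2(N)$. Put $\mathcal H=L^2(N)\ominus L^2(M)$.

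Call an $M$-bimodule *weakly coarse* if the action of the algebraic tensor product $M\odot M^{\rm op}$ is continuous for the minimal norm. On such a bimodule, $\|\Phi_X\|\le\omega(X)$. A sufficient condition is that, for $v,w$ in a set with dense linear span,
$$\langle xvy,w\rangle=\tau(T(x)y)\qquad(x,y\in M)$$
for some Hilbert–Schmidt operator $T$ on $L^2(M)$. Indeed, such a functional is given by a vector in $L^2(M\bar\otimes M^{\rm op})$, so it is min-continuous.

*Step 1: the Connes tensor power $\mathcal H^{\otimes m}$ is weakly coarse.* This idea is due to Avsec [Av].

Let $v,w$ be polynomials in the fields of $N$ with $E(v)=E(w)=0$. Such polynomials are dense in $\mathcal H$. Put $T_{v,w}(x)=E(w^*xv)$.

Normal ordering writes right multiplication by $v$ as a finite sum $\sum_\mu R_\mu A_\mu$. Here $R_\mu$ is a word in right creation operators, and $A_\mu$ is a polynomial in right annihilation operators, so $A_\mu$ preserves $L^2(M)$. Applied to $x\in M$, the terms in which $R_\mu$ uses only the first alphabet sum to $E(xv)=0$. The other terms satisfy $ER_\mu=0$. Summing over these,
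$$T_{v,w}=\sum_\mu E\,[w^*,R_\mu]\,A_\mu\big|_{L^2(M)}.$$
By (3), each commutator is a finite sum of products of creation and annihilation operators with one factor $p^{\mathcal N}$.

If $p=0$, then $T_{v,w}$ has finite rank. Otherwise it changes degree by a bounded amount and has norm $O(|p|^k)$ on $H_k$. A product of $m$ such operators is then Hilbert–Schmidt, because $\sum_kn^kp^{2mk}<\infty$. These products are exactly the operators $T$ associated with vectors $v_1\otimes\dots\otimes v_m$ and $w_1\otimes\dots\otimes w_m$.

*Step 2: $X$ is regular for $M\subset N$.*

Let $a_k$ be the norm of $\Phi_X$ on $\mathcal L=\mathcal H^{\otimes k}$. The commutant of the right $M$-action on $\mathcal L\oplus L^2(M)$ is semifinite. The four corners of its $L^2$-space are the bimodules $\mathcal L\otimes_M\overline{\mathcal L}$, $\mathcal L$, $\overline{\mathcal L}$ and $L^2(M)$.

For $\zeta\in\mathcal L$ we have $|\zeta|\in L^2(M)$ and $|\zeta^*|\in\mathcal L\otimes_M\overline{\mathcal L}\cong\mathcal H^{\otimes2k}$, since $\overline{\mathcal H}\cong\mathcal H$. On $L^2(M)$ we have $\|\Phi_X\|\le\|S_X\|\le2$. Hence (6) gives $a_k^2\le2a_{2k}$. Iterating and using Step 1,
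$$a_1\le2\,\omega(X)^{1/m}\le2c|q|.$$
So (R3) holds on $N$, with the map $\Gamma\circ E$ and error $2c|q|$.

Since $\|S_X-1\|\le c$, identity (1) gives $\|[X,\zeta]\|_2\ge\|\zeta\|_2$ for $\zeta\in\mathcal H$ when $c$ is small. Commutators with $X$ respect the decomposition $L^2(M)\oplus\mathcal H$, so (R1) holds on $N$. Thus $X$ is $(q,\kappa,2c|q|)$-regular for $M\subset N$. For small $c$, Proposition 5 gives $\rho(\pi/2)<\frac12$.

*Step 3: the endpoint.*

Let $M$ act on $L^2(N)$ by $x\cdot v\cdot y=\alpha(x)vy$. For polynomials $v,w$,
$$\langle x\cdot v\cdot y,w\rangle=\tau\big(E(w^*\alpha(x)v)\,y\big)=\tau\big(\alpha(x)\,vyw^*\big).$$
Each word occurring in $vyw^*$ has at most $\deg v+\deg w$ letters from the second alphabet, all among those occurring in $v$ or $w$. So $x\mapsto E(w^*\alpha(x)v)$ has finite rank, and this bimodule is weakly coarse. Consequently, for every unitary $u\in N$,
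$$\|u^*\alpha(X)u-X\|_2^2=2-2\langle\Phi_{\alpha(X),X}u,u\rangle\ge2-2\omega(X)\ge1.$$
This contradicts Step 2. ∎

**Proof of Theorem D.** An isomorphism $M_Q\cong L(\mathbb F_n)=M_0(n)$ preserves traces, because $L(\mathbb F_n)$ has a unique trace. If $\varepsilon_Q\le c|q|^{5/2}$ with $c$ small, Lemma 1 shows that the image of $X$ contradicts Proposition 6, with $\lambda=q$ and $m=1$. ∎

## 5. An exact solution

Now let $M=M_q(d)$ with $0<|q|\le q_0$, and let $X$ be the tuple of fields. Constants depend only on $q_0$. Assume
$$\delta:=\frac1{|q|\sqrt d}\le1.$$
We will solve $F_\lambda(y)=0$ near $X$ as soon as $\delta$ is small. For this we need to show that the cubic term $\Phi_y(y)$ carries a factor $q$.

### A four-point formula

Let $\Delta:H_{a+b+c}\to H_a\otimes H_b\otimes H_c$ be the adjoint of concatenation. It sums over the splittings of a word into three subwords, with weight $q^{\text{inversions}}$. Its norm is at most $C$, uniformly in $a,b,c$ and $d$ [Bo].

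Let $x_j\in H_{n_j}$ for $1\le j\le4$. The $q$-Wick theorem [EP] expresses $\tau(x_1x_2x_3x_4)$ as a sum over pairings of the letters with no pair inside a block, weighted by $q^{\text{crossings}}$. Group the pairings by the numbers $\nu_{jk}$ of pairs joining blocks $j$ and $k$. This gives
$$\tau(x_1x_2x_3x_4)=\sum_\nu q^{\nu_{13}\nu_{24}}\Lambda_\nu(x_1,x_2,x_3,x_4).\tag{11}$$
To form $\Lambda_\nu$, split $x_j$ by $\Delta$ into legs of degrees $\nu_{j,j-1},\nu_{j,j+2},\nu_{j,j+1}$, with indices modulo $4$. Then contract the two legs labelled $\{j,k\}$ using $(u,v)\mapsto\tau(uv)$.

Indeed, there are three kinds of crossings. Those between pairs joining the same two blocks are counted by $\tau(uv)$. Those between pairs with exactly one block in common are the inversions counted by $\Delta$. Pairs with no block in common cross exactly when their types are $13$ and $24$. Compare the triple product formula in [CIW].

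In an orthonormal basis of self-adjoint elements, $\tau(uv)$ is the standard bilinear form. So a contraction between two tensors has Hilbert norm at most the product of their norms. Hence
$$|\Lambda_\nu(x_1,x_2,x_3,x_4)|\le C\prod_j\|x_j\|_2.\tag{12}$$
Suppose now that $\nu_{13}=0$. Let $x,z$ be homogeneous tuples, one of which has orthogonal entries of equal norm. Then
$$\Big|\frac1d\sum_i\Lambda_\nu(x_i,\zeta,z_i,\zeta')\Big|\le Cd^{-1/2}\|x\|_2\|z\|_2\|\zeta\|_2\|\zeta'\|_2.\tag{13}$$
To see this, treat $\sum_i\Delta x_i\otimes\Delta z_i$ as a single tensor, none of whose legs are contracted with each other. Its norm is at most $C\|\sum_ix_i\otimes z_i\|_2=C\sqrt d\|x\|_2\|z\|_2$. If $\nu_{24}=0$, the same estimate holds for averaging in positions $2$ and $4$.

### Equivariant tuples

For elements and tuples, put $\|x\|_{\mathcal A}=\sum_n2^n\|P_nx\|_2$. By (4), $\|x\|\le C\|x\|_{\mathcal A}$ for elements $x$.

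Formula (11) decomposes $x_1x_2x_3$ into terms indexed by the triples $(\nu_{12},\nu_{13},\nu_{23})$. The corresponding term has degree
$$n_1+n_2+n_3-2(\nu_{12}+\nu_{13}+\nu_{23}).\tag{14}$$
Taking $x_3=1$, using (12) and summing a geometric series, we get $\|x_1x_2\|_{\mathcal A}\le C\|x_1\|_{\mathcal A}\|x_2\|_{\mathcal A}$.

The group $O(d)$ acts on $M$ by $\sigma_g(X_a)=\sum_bg_{ba}X_b$. Let $\mathcal V$ be the real Banach space of self-adjoint tuples $w$ with $\|w\|_{\mathcal A}<\infty$ and
$$\sigma_g(w_a)=\sum_bg_{ba}w_b\qquad(g\in O(d)).$$
For $w\in\mathcal V$, the Gram matrices of $w$ and of each $P_nw$ are invariant, hence scalar. In particular, $\|w_a\|_{\mathcal A}=\|w\|_{\mathcal A}$. Only odd degrees occur in $w$, as one sees from $g=-1$, and $P_1w\in\mathbb RX$.

**Lemma 7.** *Let $x,y,z\in\mathcal V$ have $\mathcal A$-norm at most $1$.*

1. *$\|\Phi_{x,z}(y)\|_{\mathcal A}\le C|q|$.*
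2. *$\|[y_az_i]_{i,a}\|\le C|q|d$.*
3. *On $L^2(M)$ we have $\Phi_{x,z}=\Gamma_{x,z}+R$, where $\|R\|\le C|q|$, the operator $\Gamma_{x,z}$ is compact, and $\|\Gamma_{x,z}\zeta\|\le C\|\zeta\|_1$.*

*Proof.* By multilinearity, assume that $x,y,z$ are homogeneous of degrees $n_1,n_2,n_3$. Let $G_\nu(x,y,z)$ be the part of $(d^{-1}\sum_ix_iy_az_i)_a$ corresponding to $\nu$. Then
$$\|G_\nu(x,y,z)\|_2\le C|q|\,\|x\|_2\|y\|_2\|z\|_2.\tag{15}$$
To prove this, pair with an arbitrary homogeneous tuple in position $4$. If $\nu_{13}\nu_{24}\ge1$, use (12). If $\nu_{13}=0$, use (13) and the orthogonality of the $z_i$. If $\nu_{24}=0$, use the orthogonality of the $y_a$. In the last two cases, recall that $d^{-1/2}\le|q|$. This argument does not require $x$ to belong to $\mathcal V$.

*Part 1.* Sum (15) over $\nu$. By (14), the weights give a convergent geometric series.

*Part 2.* For a fixed triple $(\nu_{12},\nu_{13},\nu_{23})$, the map $x\mapsto G_\nu(x,y,z)$ shifts degree by a constant. Thus (15) holds for all $x\in L^2(M)^d$. There are at most $(n_2+1)^2(n_3+1)\le C2^{n_2+n_3}$ triples. Finally, the norm of a matrix over $M$ equals the norm of its right action on row vectors in $L^2(M)^d$.

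*Part 3.* Put a single element $\zeta$ in position $2$. There are at most $(n_1+1)^2(n_3+1)$ triples. Let $R$ collect the terms with $\nu_{24}\ge1$. For each triple, they define an operator that shifts degree by a constant. Its norm is at most $C|q|\|x\|_2\|z\|_2$, by (12) if $\nu_{13}\ge1$ and by (13) otherwise.

Let $\Gamma_{x,z}$ collect the terms with $\nu_{24}=0$. Each maps one space $H_k$ to one space $H_{k'}$, with $k,k'\le n_1+n_3$, so it has finite rank. By (12), (4) and the dual form of (4), its norm from $L^1(M)$ to $M$ is at most $C(n_1+n_3+1)^2\|x\|_2\|z\|_2$. The weight $2^{n_1+n_3}$ absorbs all the polynomial factors. ∎

**Proposition 8.** *If $\delta\le c$, there are $y=y^q\in\mathcal V$ and $\lambda=\lambda(q)\in\mathbb R$ such that*
$$F_\lambda(y)=0,\qquad\|y\|_2=1,\qquad\|y-X\|_{\mathcal A}\le C\delta,\qquad|\lambda-q|\le Cd^{-1/2}.$$
*The tuple $y$ is $(q,C,Cd^{-1/2})$-regular in $M$, and $\omega(y)\le Cd^{-1/2}$. For fixed $d$, the function $\lambda(q)$ is continuous.*

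*Proof.* **A modified equation.** Let $\mathcal V_0=\{w\in\mathcal V:P_1w=0\}$. Put $h(w)=(2d)^{-1}\sum_i[w_i,X_i]$, which is skew-adjoint and $O(d)$-invariant. Define $\Theta:\mathcal V_0\oplus\mathbb R\to\mathcal V$ by
$$\Theta(w,\mu)=q^{-1}F_{q(1+\mu)}(X+w)+[X+w,h(w)].$$
The last term removes the degeneracy caused by unitary conjugation. By Lemma 7(1) and the product estimate, $\Theta$ is a polynomial map whose multilinear coefficients have norm at most $C$.

By Lemma 1, $\|\Theta(0)\|_{\mathcal A}\le C\delta$, since $\Theta(0)$ has degree at most $3$. By Lemmas 1 and 3, the derivative of $\Theta$ at $0$ differs from
$$L(w,\mu)=(q^{\mathcal N-1}-1)w-\mu X$$
by at most $C\delta(\|w\|_2+|\mu|)$ in $\|\cdot\|_2$. The difference changes the degree of $w$ by at most $2$, and its $\mu$-term has degree at most $3$. It therefore has norm at most $C\delta$ for the $\mathcal A$-norms as well.

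The map $L$ is invertible, with $\|L^{-1}\|\le C$, because $\mathcal V_0$ contains only degrees $\ge3$. For small $\delta$, the map $\mathrm{id}-L^{-1}\Theta$ is thus a $\frac12$-contraction of a ball of radius $C\delta$ about $0$. Let $(w,\mu)$ be its fixed point, and put $\tilde y=X+w$ and $\lambda=q(1+\mu)$.

The iterates starting from $0$ are finite combinations of words, with coefficients continuous in $q$. Their $\mu$-components converge uniformly in $q$, so $\lambda$ is continuous.

**The original equation.** On self-adjoint tuples, consider
$$U_\lambda(Y)=\langle F_\lambda(Y),Y\rangle=d^{-2}\sum_{i,a}\tau(Y_iY_aY_iY_a)-\lambda\tau(S_Y^2).\tag{16}$$
Its gradient is $4F_\lambda(Y)$, and it is invariant under unitary conjugation. Hence $F_\lambda(\tilde y)$ is orthogonal to $[\tilde y,h(w)]$. But $\Theta(w,\mu)=0$ says that $F_\lambda(\tilde y)=-q[\tilde y,h(w)]$. So $F_\lambda(\tilde y)=0$. Since $F_\lambda$ is homogeneous, $y=\tilde y/\|\tilde y\|_2$ is also a solution.

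**Regularity.** Put $z=y-X$, so that $\|z\|_{\mathcal A}\le C\delta$, and recall that $|q|\delta=d^{-1/2}$. Condition (R1) passes from $X$ to $y$, because $\|[z,\zeta]\|_2\le C\delta\|\zeta-\tau(\zeta)\|_2$.

We have $|q|\|S_y-1\|\le Cd^{-1/2}$, and
$$(K_y-K_X)_{ia}=z_aX_i+y_az_i-q(z_iX_a+y_iz_a).$$
Apply Lemma 7(2) to the first two terms and the entrywise bound to the rest. This gives $\|K_y-K_X\|\le C|q|\delta d$, proving (R2).

By Lemma 7(3), $\Phi_y=\Phi_X+\Phi_{z,X}+\Phi_{y,z}$ is within $Cd^{-1/2}$ of the compact operator
$$\Gamma=q^{\mathcal N}+\Gamma_{z,X}+\Gamma_{y,z}.$$
Averaging $\Gamma$ with $\zeta\mapsto\Gamma(\zeta^*)^*$ makes it $*$-preserving and proves (R3).

In particular, the essential norm of $\Phi_y$ is at most $Cd^{-1/2}$. Since $M$ is a $\mathrm{II}_1$ factor, the algebra $M\odot M^{\rm op}$ is simple. Its representation in the Calkin algebra of $L^2(M)$ is therefore injective. The resulting $C^*$-norm dominates the minimal one, so $\omega(y)\le Cd^{-1/2}$. ∎

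**Proof of Theorems A and B.** Suppose $d\ge(C/q^2)^m$, so that $d^{-1/2}\le(|q|/\sqrt C)^m$. For $C$ large, independently of $m$, Proposition 8 gives a regular tuple $y$ in $M_q(d)$ satisfying (10), $\|y\|_2=1$ and $\omega(y)\le(c|q|)^m$. Isomorphisms of $\mathrm{II}_1$ factors preserve these properties. Proposition 6 now gives both non-isomorphism statements.

For the last assertion of Theorem B, fix $n$, take $p=q$, and choose $m$ with $nq^{2m}<1$. ∎

## 6. Continuum many factors

We prove Theorem C by showing that one factor can account for only countably many values of $\lambda(q)$. The separability argument is of a familiar type; compare [Oz].

Shrink $J$ so that it is compact and does not contain $0$. Constants now depend on $J$. Let $d$ be large and put $\varepsilon=d^{-1/2}$. By Proposition 8, $\lambda$ is continuous on $J$ and $|\lambda(q)-q|\le C\varepsilon$. So $\lambda(J)$ is a nondegenerate interval.

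Each $y^q$ is an orthonormal tuple of elements of trace zero. Since $\|y^q-X\|_{\mathcal A}\le C\varepsilon$, it is $(q,C,C\varepsilon)$-regular with the choice $\Gamma=q^{\mathcal N}$ in (R3).

**Claim.** *For any factor $M$, the set $\{\lambda(q):q\in J,\ M_q(d)\cong M\}$ is countable.*

Suppose not. Choose one $q$ for each value in this set, and transport $y^q$ into $M$. The space $J\times L^2(M)^d$ is separable. So there are chosen parameters $q,q'$ with
$$\lambda:=\lambda(q)\ne\lambda':=\lambda(q'),\qquad|q-q'|\le\varepsilon,$$
and with $\|y^q-y^{q'}\|_2$ as small as we wish. Identify $M$ with $M_q(d)$ and write $y=y^q$.

Let $\mathcal O$ be the orbit of $y^{q'}$ under unitary conjugation and the action of $O(d)$ on the indices. Put $\rho=\operatorname{dist}_2(y,\mathcal O)$. By equivariance, each $Y\in\mathcal O$ is the image of $y^{q'}$ under an automorphism of $M$. Hence $F_{\lambda'}(Y)=0$ and $Y$ is $(q',C,C\varepsilon)$-regular. As $|q-q'|\le\varepsilon$, it is also $(q,C,C\varepsilon)$-regular. Put $Z=Y-y$ and $\eta=\|Z\|_2$.

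The polynomial $U_\lambda$ of (16) vanishes at $y$, and so does its gradient. Every remaining term in its expansion at $y$ contains at least two factors from $Z$, so $|U_\lambda(Y)|\le C\eta^2$. On the other hand, $U_\lambda(Y)=(\lambda'-\lambda)\tau(S_Y^2)$ and $\tau(S_Y^2)\ge1$. Therefore
$$|\lambda-\lambda'|\le C\eta^2,\qquad\|F_\lambda(Y)\|_2\le C\eta^2.\tag{17}$$
In particular, $\rho>0$.

The real matrix $A=[\tau(Y_ay_b)]$ is a contraction, and $\eta^2=2d^{-1}\operatorname{Tr}(1-A)$. Rotating $Y$ by means of the polar decomposition of $A$, we may assume $0\le A\le1$ without increasing $\eta$. If $\Pi$ is the projection onto the span of the $y_b$, then
$$\|\Pi Z\|_2^2=d^{-1}\operatorname{Tr}\big((1-A)^2\big)\le\eta^2/2.$$
The elements $y_b-X_b$ are orthogonal and have $2$-norm at most $C\varepsilon$, so $\|\Pi-P_1\|\le C\varepsilon$. Since $P_0Z=0$,
$$\|q^{\mathcal N-1}Z\|_2^2\le q^2\eta^2+(1-q^2)\|P_1Z\|_2^2\le\Big(\frac{1+q^2}2+C\varepsilon\Big)\eta^2.$$
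Proposition 4, applied to $y$ and $Y$ with $N=M$, and (17) now give
$$\rho\le\Big(\sqrt{\tfrac{1+q^2}2}+C\varepsilon+C\eta^{2/3}\Big)\eta.$$
Let $\eta$ tend to $\rho$. For large $d$ and small $\rho$, the bracket tends to a number less than $1$. This contradicts $\rho>0$ and proves the claim.

The interval $\lambda(J)$ has the cardinality of the continuum, and each isomorphism class accounts for only countably many of its points. Theorem C follows. ∎
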